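\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_\ell}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mir}{\mathrm{Mir}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title{Most tame local systems do not come from abelian varieties}
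\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an affine curve of negative Euler characteristic over a finite field, other than the complement of a single closed point in the projective line. We show that, among the irreducible tame local systems of rank $n$ on $X$, the proportion coming from abelian varieties is $O(n^{-1+\varepsilon})$. For tame local systems on these curves, this confirms an expectation of Brommer-Wierig and Lam. The proof bounds the average Frobenius slope at a puncture in terms of Gauss sums, and then chooses a $p$-adic place at which this average is extreme.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the result}
Let $C$ be a smooth, projective, geometrically connected curve of genus $g_C$ over a finite field $\Fq$ of characteristic $p$, and let $\ell\ne p$ be a prime. Brommer-Wierig and Lam \cite{BWL} showed that, for a suitable finite set $S$ of closed points, $X=C\setminus S$ carries a $\Qlbar$-local system of geometric origin lying outside the Tannakian category generated by abelian schemes. They expect much more: on a fixed curve with $\chi(X)=2-2g_C-\deg S<0$, \emph{most} local systems of geometric origin should have this property \cite[\S1.2]{BWL}.

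We make this precise by counting. Fix an id\`ele $\mathbf a$ of degree one with trivial components at $S$. Let $\mc T_n$ be the set of isomorphism classes of irreducible, tamely ramified $\Qlbar$-local systems of rank $n$ on $X$ whose determinant, viewed as an id\`ele class character, is trivial on $\mathbf a$. Every irreducible tame local system of rank $n$ is a constant twist of a member of $\mc T_n$. By the work of L.~Lafforgue \cite{La}, the set $\mc T_n$ is finite, and each member is of geometric origin over a dense open subset of $X$.

\begin{defn}
Let $w\geq1$. A local system on $X$ is \emph{generated in degree $\le w$} if its restriction to some dense open $X'\subseteq X$ lies in the Tannakian category generated by finitely many sheaves $\mathrm R^if_*\Qlbar$, with $f$ smooth and projective over $X'$ and $i\le w$.
\end{defn}

A local system which comes from a family of abelian varieties, even over a dense open subset only, is generated in degree $\le 1$.

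\begin{thm}\label{thm:main}
Suppose that $S\neq\emptyset$, that $\chi(X)<0$, and that $X$ is not the complement of a single closed point in $\mathbb P^1$. For every $\varepsilon>0$ there is a constant $c(X,\varepsilon)$ such that, for all $n,w\geq1$,
\[
\#\{\mc E\in\mc T_n:\mc E\text{ is generated in degree}\le w\}\le c(X,\varepsilon)\,w\,n^{-1+\varepsilon}\,\#\mc T_n .
\]
In particular, the proportion of members of $\mc T_n$ which come from a family of abelian varieties tends to $0$ as $n\to\infty$.
\end{thm}

Thus for $g_C\geq1$ any single puncture suffices, in every characteristic and without extending $\Fq$. Along the way we determine the size of $\mc T_n$. Write $q_y$ for the cardinality of the residue field $k_y$ at $y$, and put
\[
N_n=n\,\frac{\#\mathrm{Pic}^0(C)}{q-1}\,q^{(g_C-1)(n^2-1)}\,\zeta_C(2)\cdots\zeta_C(n)\prod_{y\in S}\prod_{i=1}^n(q_y^i-1).
\]

\begin{thm}\label{thm:count}
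For $X$ as in Theorem \ref{thm:main}, we have $\#\mc T_n=N_n(1+O(q^{-cn}))$ for some $c>0$.
\end{thm}

\subsection{Discussions: existence versus density}
The examples in \cite{BWL} are pullbacks of hypergeometric local systems on $\mathbb P^1\setminus\{0,1,\infty\}$, arising from the Dwork family or from \cite[Appendix A]{DK}. The obstruction used there is that the adjoint local system must have slopes in $[-1,1]$. We use the same obstruction, but we must verify it for local systems of which no explicit description is available.

Counts of local systems, such as those of Deligne--Flicker \cite{DF} and Yu \cite{Yu}, are usually studied with the rank fixed and the finite field growing. Here the field is fixed and the rank grows.

We do not prove the expectation of \cite{BWL} in full. Our method needs a puncture, so it says nothing about projective curves. We also do not count wildly ramified local systems. The exclusion of $\mathbb P^1$ minus one closed point comes from Lemma \ref{lem:simple}; such a curve is covered after any extension of $\Fq$ which splits the point.

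\subsection{Sketch of proof}
Fix a puncture $x$. The inertia at $x$ breaks a typical $\mc E\in\mc T_n$ into about $\log n$ blocks, each with a single Frobenius slope. If $\mc E$ comes from abelian varieties, then consecutive slopes differ by at most $1$. So all slopes at $x$ are small, at \emph{every} $p$-adic place of the coefficients.

On the automorphic side, the slope of a block is read off from the eigenvalue of a Hecke operator $\mc U$ at $x$. This operator is the product of an Atkin--Lehner operator and an intertwining operator $J$ of the finite group $\GL_n(k_x)$. Since most parabolic bundles have only scalar endomorphisms, the valuation of $\det\mc U$ is controlled by that of $\det J$. We show that the latter, divided by the dimension, is the valuation of a product of Gauss sums, up to a bounded error. By Stickelberger's theorem we can choose a $p$-adic place, depending on the local monodromy, at which this valuation is very small. As the eigenvalues of $\mc U$ are integral, almost all of them then have small valuation. This corresponds to a slope of large absolute value.

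Several ingredients are borrowed. The stratification of nilpotent endomorphisms in \S\ref{ss:simple} follows Schiffmann \cite{Sch} and Garc\'ia-Prada--Heinloth--Schmitt \cite{GHS}. The Fourier transforms in \S\ref{ss:det} are an integral form of an argument of Bernstein--Zelevinsky \cite{BZ}. The use of an Atkin--Lehner operator to control a sum of slopes is familiar from modular forms; see for instance \cite{WXZ}.

\subsection{Notation}
From now on $X$ is as in Theorem \ref{thm:main}. We fix $x\in S$ with
\begin{equation}\label{eq:x}
2g_C-2+\deg(S\setminus\{x\})\geq0 .
\end{equation}
Any $x$ will do if $g_C\ge1$, and a point of minimal degree will do if $g_C=0$. Put $k=k_x$ and $Q=q_x$. Let $F$ be the function field of $C$ and $\A$ its ring of ad\`eles.

We fix an isomorphism $\Qlbar\simeq\mathbb C$. A \emph{valuation} $v$ is a valuation of $\mathbb C$ obtained from an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$, normalized by $v(Q)=1$. Its valuation ring is $\mc O$.

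We may assume that $n$ is large, and we put $L=\lceil\log^2n\rceil$. Implied constants depend only on $X$ and $\varepsilon$. In an expression $q^{-cn}$, the letter $c$ denotes a positive constant depending only on $X$.

\section{Reminder on tame cusp forms}

\subsection{Finite general linear groups}\label{ss:finite}
We refer to \cite[\S2]{Ze} for the following facts. Let $G=\GL_n(k)$, let $U$ be its upper unipotent subgroup, and let $\psi$ be the generic character of $U$ given by a nontrivial additive character of $k$. We write $\times$ for parabolic induction. A cuspidal representation $\tau$ of $\GL_d(k)$ is said to have \emph{degree} $d$. It corresponds to a Frobenius orbit of $d$ characters $\theta$ of $\mathbb F_{Q^d}^\times$.

A \emph{type} is a multiset $s$ of cuspidal representations. Their product has a unique generic constituent $\sigma_s$, and $\Ind_U^G\psi=\bigoplus_{\deg s=n}\sigma_s$. If $\tau$ has degree $d_\tau$ and multiplicity $m_\tau$ in $s$, then
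\[
\dim\sigma_s=[G:U]\,\PP(s),\qquad \PP(s)=\prod_\tau\frac{Q^{-d_\tau m_\tau}}{\prod_{i=1}^{m_\tau}(1-Q^{-d_\tau i})}.
\]
So $\PP$ is a probability measure on the types of each degree. Since $\PP(s'+s'')\le\PP(s')\PP(s'')$, we get
\begin{equation}\label{eq:sub}
\sum_{\deg s=n,\ s\supseteq s'}\PP(s)\le\PP(s').
\end{equation}

Let $\rho,\rho'$ be irreducible representations of $\GL_a(k),\GL_b(k)$ with disjoint cuspidal supports, and let $\sw=\sm0{1_a}{1_b}0$. Write $P_{a,b}$ for the upper block triangular group and $N_{a,b}$ for its unipotent radical. The \emph{intertwining operator} is
\[
J\colon\rho\times\rho'\to\rho'\times\rho,\qquad Jf(g)=\sum_{u\in N_{b,a}}f(\sw ug),
\]
where the tensor factors are swapped. It preserves the lattices induced from stable lattices in $\rho$ and $\rho'$. If $J'$ is the operator in the other direction, then
\begin{equation}\label{eq:JJ}
J'J=Q^{ab}.
\end{equation}
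Indeed $\rho\times\rho'$ is irreducible, so $J'J$ is a scalar, which one finds by applying it to a function supported on $P_{a,b}$ and evaluating at $1$.

Now let $\tau,\tau'$ be distinct cuspidal representations of degrees $a,b$, with characters $\theta,\theta'$ and nonzero $\psi$-eigenvectors $\xi,\xi'$. Let $f_{\tau,\tau'}\in\tau\times\tau'$ be the $\psi$-eigenvector supported on $P_{a,b}\sw U$ with value $\xi\otimes\xi'$ at $\sw$. Then $Jf_{\tau,\tau'}=\Gamma(\tau,\tau')f_{\tau',\tau}$, where $\Gamma(\tau,\tau')$ is the Shahidi gamma factor. By \cite{SZ,YZ} (see \cite[\S2]{Ze}), it equals, up to a root of unity, the Gauss sum of the character $(\theta\circ\mathrm N)(\theta'\circ\mathrm N)^{-1}$ of $(\mathbb F_{Q^a}\otimes_k\mathbb F_{Q^b})^\times$. Here $\mathrm N$ denotes the norms to the two factors.

Given a valuation $v$, with Teichm\"uller character $\omega$, write $\theta=\omega^{-(Q^a-1)\alpha}$. We call $\alpha\in\mathbb Q/\mathbb Z$ an \emph{exponent} of $\tau$. Let $\langle\alpha\rangle$ be the mean of the periodic sequence of fractional parts $\{p^j\alpha\}$. By Stickelberger's theorem, $v(\Gamma(\tau,\tau'))/ab$ is the mean over $i$ of $\langle\alpha-Q^i\alpha'\rangle$. As $\langle\cdot\rangle$ is subadditive,
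\begin{equation}\label{eq:stick}
v(\Gamma(\tau,\tau'))\le ab\,(\langle\alpha\rangle+\langle-\alpha'\rangle).
\end{equation}

\subsection{Cusp forms}\label{ss:cusp}
Let $K=\prod_y\GL_n(\mathfrak o_y)$, and let $K(S)$ be the kernel of $K\to G_S=\prod_{y\in S}\GL_n(k_y)$. The set
\[
\mc Y=\GL_n(F)\backslash\GL_n(\A)/\mathbf a^{\mathbb Z}K(S)
\]
classifies vector bundles of rank $n$ and degree in $[0,n)$ with a trivialization over $S$. Let $\mc A$ be the space of finitely supported functions on $\mc Y$.

Fix a nontrivial character $\Psi$ of $F\backslash\A$. We use the same letter for the associated generic character of the upper unipotent group, and write $W_f$ for the Whittaker coefficient of $f\in\mc A$. Choose $t_0=\mathrm{diag}(z^{n-1},\dots,z,1)$, where $z$ is an id\`ele such that $\Psi(z\,\cdot)$ has conductor $\mathfrak o_y$ for $y\notin S$ and $\mathfrak p_y$ for $y\in S$. This gives a generic character $\psi=\prod\psi_y$ of the upper unipotent subgroup $U_S\subset G_S$. Let $e_\psi$ be the projector onto the eigenspace $\mc A^\psi$. The functional $W^0(f)=W_f(t_0)$ satisfies $W^0\circ e_\psi=W^0$.

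The \emph{height} of $g\in\GL_n(\A)$ is the least degree of an effective divisor bounding the poles of the entries of $g^{\pm1}$.

\begin{lem}\label{lem:whit}
Let $t$ be diagonal and $\kappa\in K$. The functional $f\mapsto W_f(t_0t\kappa)$ on $\mc A$ vanishes unless all $t_i/t_{i+1}$ are integral. In that case it equals $f\mapsto W^0(hf)$, for a Hecke operator $h$ of level $K(S)$ supported on elements whose height is at most that of $t$.
\end{lem}

\begin{proof}
The vanishing follows from $K(S)$-invariance, and the second assertion is local.

Let $y\in S$, and let $K_y(1)$ be the principal congruence subgroup. The set $K_y(1)t\kappa K_y(1)$ is a union of cosets $ut\kappa K_y(1)$ with $u$ upper unipotent and $u\equiv1 \bmod \mathfrak p_y$. So a multiple of its characteristic function works.

Let $y\notin S$. Composing $W^0$ with the spherical double coset of $t$ gives a positive multiple of $W_f(t_0t)$, plus a combination of the $W_f(t_0t')$ with $t'$ dominant and smaller than $t$ in the dominance order. We conclude by induction.
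\end{proof}

By \cite[Th.~VI.9, Cor.~VII.5]{La}, the set $\mc T_n$ is in bijection with the cuspidal automorphic representations $\pi$ of $\GL_n(\A)/\mathbf a^{\mathbb Z}$ having $\pi^{K(S)}\neq0$, compatibly with the local Langlands correspondence at every place. Here we use the standard description of depth zero representations (see \cite{MP}). For $y\in S$, the representation $\pi_y$ has $K_y(1)$-invariants exactly when its supercuspidal support $\rho_1,\dots,\rho_r$ has depth zero, that is, when its parameter is tame. The invariants of $\rho_i$ then form a cuspidal representation $\tau_i$ over $k_y$, and those of $\rho_1\times\dots\times\rho_r$ form $\tau_1\times\dots\times\tau_r$. For $y=x$ we call $\{\tau_1,\dots,\tau_r\}$ the \emph{type} of $\pi$, or of the corresponding local system.

It follows that $\pi^{K(S)}$ contains at most one $\psi$-eigenline, and the same holds for representations induced from cuspidal ones. Since $\pi$ is generic, Lemma \ref{lem:whit} shows that it does contain one. By multiplicity one \cite{Sh}, $\#\mc T_n$ is the dimension of the cuspidal part of $\mc A^\psi$.

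\section{Counting tame local systems}

\subsection{Most parabolic bundles are simple}\label{ss:simple}
A \emph{parabolic bundle} is a vector bundle on $C$ with a flag, repetitions allowed, in its fiber at each $y\in S$. Subbundles and quotients carry the induced flags. Short exact sequences are then locally split, so extensions are classified by $\mathrm H^1$ of the sheaf $\mc Hom$ of flag-preserving maps. We write $\chi(\cdot,\cdot)$ for the Euler characteristic of this sheaf.

We call a parabolic bundle $E$ \emph{simple} if $\End E=\Fq$, and \emph{$R$-bounded} if the Harder--Narasimhan slopes of the underlying bundle lie in $[-R,R]$. The \emph{class} of $E$ records its degree and the dimensions of the graded pieces of its flags. The \emph{mass} of a groupoid is the sum of $1/\#\Aut$ over its isomorphism classes.

Let $\beta$ be a class of rank $r$, with flag varieties $\mathrm{Fl}_y$. By Siegel's formula \cite{We}, the bundles of class $\beta$ have mass
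\[
\mu(\beta)=\frac{\#\mathrm{Pic}^0(C)}{q-1}\,q^{(g_C-1)(r^2-1)}\zeta_C(2)\cdots\zeta_C(r)\prod_{y\in S}\#\mathrm{Fl}_y(k_y).
\]
Write $\mu(\beta)=q^{d(\beta)}u(\beta)$, where
\[
d(\beta)=-\chi(\beta,\beta)=(g_C-1)r^2+\sum_{y\in S}\deg y\,\dim\mathrm{Fl}_y .
\]
A flag variety with graded dimensions $r_i$ has $q_y^{\dim}\phi(r)/\prod\phi(r_i)$ points, where $\phi(r)=\prod_{i\le r}(1-q_y^{-i})\in(\frac14,1]$. Hence $1\ll u(\beta)\le e^{O(r)}$, and $u(\beta)\ll u(\beta')$ if the graded dimensions of $\beta$ are at most those of $\beta'$. These bounds are uniform over finite extensions of $\Fq$.

\begin{lem}\label{lem:simple}
There is a constant $B$ with the following property. Let $\beta$ be a class of rank $n\geq1$, with complete flags at $S\setminus\{x\}$, whose flag at $x$ has a member of dimension or codimension $m\le n/2$. Then for $R\geq\max(n,2)$,
\[
\sum_{\substack{E\text{ of class }\beta\\ R\text{-bounded}}}\frac{\#(\End E\setminus\Fq)}{\#\Aut E}\le\mu(\beta)\sum_{j=1}^n\big(R^Bq^{-m/4}\big)^j .
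\]
The number of isomorphism classes of such $E$ which are not simple is at most twice this bound.
\end{lem}

\begin{proof}
The last assertion holds because $\#\Aut E\le2\,\#(\End E\setminus\Fq)$ if $E$ is not simple. The left side is the mass of the pairs $(E,\vartheta)$ with $\vartheta$ a nonscalar endomorphism. We estimate it in three steps; the first two are uniform over finite extensions of $\Fq$.

\emph{Step 1: injections.} Let $\gamma$ be a class of rank $r\le n$ and let $D'$ be a parabolic bundle of rank $r'\le r$, both of degree $O(nR)$. Put
\[
I(D',\gamma)=q^{-\chi(D',\gamma)}\sum_{D\text{ of class }\gamma}\frac{\#\Inj(D',D)}{\#\Aut D}.
\]
Suppose that $r'<r$. By Siegel's mean value theorem \cite{We}, the sum of an ad\`elic Schwartz function over the $r\times r'$ matrices of rank $r'$ over $F$, averaged over $\mathrm{SL}_r(F)\backslash\mathrm{SL}_r(\A)$, equals its integral. This gives $I(D',\gamma)=\mu(\gamma)$.

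Suppose that $r'=r$. We claim that $I(D',\gamma)\le R^{O(r)}q^{d(\gamma)}$. The sum now counts the $D\supseteq D'$ of class $\gamma$. There are $R^{O(1)}$ choices for the colengths at the points of $S$, and we fix them. This determines the degree $l$ of $D/D'$ away from $S$. The number of choices away from $S$ is the coefficient of $T^l$ in $\prod_{i=0}^{r-1}Z_X(q^iT)$, which is $O((l+1)q^{rl})$. At $y\in S$, fix one admissible lattice chain $D_y$. Any other is $g^{-1}D_y$, with $g\in\Hom(D'_y,D_y)$ of unit determinant. Comparing additive volumes, their number is at most
\[
\mathrm{vol}\Hom(D'_y,D_y)/\mathrm{vol}\Aut D_y\le4^r[\Hom(D'_y,D_y):\End D_y].
\]
The product of these indices and $q^{rl}$ is $q^{\chi(D',\gamma)+d(\gamma)}$, which proves the claim.

\emph{Step 2: nilpotent endomorphisms.} Let $\vartheta$ be nilpotent. Put $D=\ker\vartheta$, let $\vartheta'$ be the induced endomorphism of $E'=E/D$, and put $D'=\ker\vartheta'$. Giving $(E,\vartheta)$ amounts to giving an extension $E$ of $E'$ by $D$ and an injective lift $\iota\colon E'\to E$ of $\vartheta'$.

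Fix $D$ and $(E',\vartheta')$. Extensions with an arbitrary lift $\iota$ are classified by $\mathbb H^1$ of the complex
\[
\mc Hom(E',D)\xrightarrow{\ \circ\vartheta'\ }\mc Hom(E',D),
\]
and have automorphism group $\mathbb H^0$. The Euler characteristic is zero, so their mass is $\#\mathbb H^2$. The cokernel of the differential maps onto $\mc Hom(D',D)$ with torsion kernel. Hence $\mathbb H^2=\mathrm{Ext}^1(D',D)$, and $\iota\mapsto\iota|_{D'}$ is a linear surjection $\mathbb H^1\to\Hom(D',D)$. The lift $\iota$ is injective exactly when $\iota|_{D'}$ is, so the injective lifts have mass $q^{-\chi(D',D)}\#\Inj(D',D)$.

By induction, the pairs for which $\ker\vartheta^i/\ker\vartheta^{i-1}$ has class $\gamma_i$ for all $i$ have mass at most $\prod_i\sup_{D'}I(D',\gamma_i)$, where $D'$ runs over the bundles of class $\gamma_{i+1}$.

\emph{Step 3: arbitrary endomorphisms.} The primary component of $\vartheta$ belonging to an irreducible polynomial of degree $e$ is a parabolic bundle on $C\otimes\mathbb F_{q^e}$ with a nilpotent endomorphism. Apply Step 2 to each component. Over $\overline{\mathbb F}_q$, this cuts $E$ into pieces of classes $\beta_i$ and ranks $n_i$. Their degrees are $O(nR)$, because kernels and images of endomorphisms are subsheaves of $E$.

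Write $\max n_i=n-j$. Then $j\ge1$, since $\vartheta$ is not a scalar. For given $j$ there are at most $j+1$ pieces, and $R^{O(j)}$ choices of the polynomials and the classes. If $j<n/2$, the largest piece is defined over $\Fq$ and falls under the case $r'<r$ of Step 1, so it contributes $O(u(\beta)q^{d(\beta_i)})$. In all cases, each choice therefore contributes at most
\[
R^{O(j)}\mu(\beta)q^{-\Delta},\qquad\Delta=d(\beta)-\sum_id(\beta_i).
\]

It remains to show that $\Delta\geq mj/4$. The genus and the points of $S\setminus\{x\}$ contribute
\[
\big(g_C-1+\tfrac12\deg(S\setminus\{x\})\big)\Big(n^2-\sum n_i^2\Big)
\]
to $\Delta$, and this is nonnegative by \eqref{eq:x}. Each geometric point over $x$ contributes at least $\Sigma=\sum_{i\neq i'}m_im'_{i'}$. Here $n_i=m_i+m_i'$ is the decomposition induced by the given member of the flag, with $\sum m_i=m$ and $\sum m'_i=m'=n-m$.

If all $m_i'\le m'/2$, then $\Sigma\geq mm'/2\geq mj/4$. Otherwise say $m'_1>m'/2$, and put $l=m-m_1$ and $l'=m'-m'_1$. Then $\Sigma\geq(m-l)l'+l(m'-l')\geq\max(ml',ml/2)$. As $j\le l+l'$, we get $\Sigma\geq mj/3$.
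\end{proof}

We record two consequences, for $R=n^{O(1)}$. First,
\begin{equation}\label{eq:small}
\text{if $m\geq L$, the bound in Lemma \ref{lem:simple} is at most $\mu(\beta)q^{-m/5}$.}
\end{equation}

Second, call a $U_S$-orbit of trivializations over $S$ a \emph{$U$-structure}. A bundle of rank $r$ with complete flags has $\prod_y(q_y-1)^r$ compatible $U$-structures. By the lemma, the number of $R$-bounded bundles of rank $r\le n$ with $U$-structure is at most $n^{O(r)}N_r$, and at most $n^{O(1)}N_r$ if $r\geq n/2$. Now $N_r\asymp rq^{(-\chi(X)r^2+r\deg S)/2}$. So if $n=\sum n_i$ and $\max n_i=n-j$, then
\begin{equation}\label{eq:levi}
\prod_i\#\{R\text{-bounded bundles of rank $n_i$ with $U$-structure}\}\le n^{O(j)}q^{-nj/2}N_n\qquad(j\geq1).
\end{equation}

\subsection{Proof of Theorem \ref{thm:count}}\label{ss:count}
Let $\Omega\subset\mc Y$ be the finite set of $n^3$-bounded points, and let $\mc A_\Omega^\psi\subset\mc A^\psi$ be the space of functions supported on $\Omega$.

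A bundle outside $\Omega$ has a slope greater than $n$, so it receives a nonzero map from a fixed line bundle of degree $n-g_C$. By Siegel's mean value theorem, such bundles form a fraction at most $q^{2n-n^2}$ of the mass. The total mass of the bundles with $U$-structure and degree in $[0,n)$ is $N_n$. Those whose underlying parabolic bundle is simple have no nontrivial automorphisms, so each supports a $\psi$-eigenline. By \eqref{eq:small} with $m=\lfloor n/2\rfloor$, we obtain
\[
\dim\mc A^\psi_\Omega=N_n(1+O(q^{-cn})).
\]
Theorem \ref{thm:count} now follows from the next proposition.

\begin{prop}\label{prop:cusp}
Every cusp form in $\mc A$ is supported on $\Omega$. The orthogonal complement $\mc N$ of the cusp forms in $\mc A_\Omega^\psi$ has dimension $O(q^{-cn}N_n)$.
\end{prop}

\begin{proof}
An element $g\in\GL_n(\A)$ defines a bundle $E$ with a complete flag of subbundles $E_i$. Put $l_i=\deg E_i/E_{i-1}$. Let $W_if$ be the Fourier coefficient of $f$ with respect to $\Psi$ along the unipotent radical of the parabolic subgroup of type $(i,1,\dots,1)$. Thus $W_nf=f$ and $W_1f=W_f$. We have the expansion of Piatetski-Shapiro and Shalika \cite{Sh},
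\[
W_{i+1}f(g)=c_if(g)+\sum_{\gamma\in\Mir_i(F)\backslash\GL_i(F)}W_if(\gamma g).
\]
Here $\Mir_i$ is the mirabolic subgroup, and $c_if(g)$ is a weighted average of the constant term of $f$ along $P_{i,n-i}$ at points $ug$ with $u$ upper unipotent. By $K(S)$-invariance, $W_if(g)\neq0$ forces $l_{i'}\le l_{i'+1}+O(1)$ for all $i'\geq i$.

Suppose that $f$ is nonzero at a point of $\mc Y$. By Riemann--Roch we can represent this point by an element $g$ with $l_n\le g_C+1$. As long as the constant terms which we meet vanish, the expansion produces representatives of the same point at which $W_{n-1}f,W_{n-2}f,\dots$ are nonzero, with $l_{n-1},l_{n-2},\ldots\le O(n)$. If $f$ is cuspidal, all slopes of $E$ are therefore at most $O(n)$, and hence at least $-O(n^2)$. This proves the first assertion. It also shows that \eqref{eq:levi} bounds $\prod_i\#\mc T_{n_i}$.

Now let $f\in\mc N$. Since $E$ is $n^3$-bounded, the degrees $l_i$ which we meet are at least $-O(n^4)$, and the bundles $E_i$ and $E/E_i$ are $n^5$-bounded. Using the invariance of $W_f$ under the center $F^\times$, we see that $f$ is determined by
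\begin{enumerate}
\item[(a)] its constant terms along the $P_{i,n-i}$ at pairs of $n^5$-bounded bundles, and
\item[(b)] the values $W_f(t_0t\kappa)$, with $\kappa\in K$ and $t$ of height $n^{O(1)}$.
\end{enumerate}
Up to a scalar, a functional in (a) is given by two bundles with $U$-structure and, at each $y\in S$, one of $\binom ni$ relative positions. By \eqref{eq:levi}, there are $O(q^{-cn}N_n)$ of these.

By Lemma \ref{lem:whit}, a functional in (b) has the form $W^0\circ h$, where $h=e_\psi he_\psi$ is supported in height $n^{O(1)}$. Let $n=n_1+\dots+n_r$ with $r\geq2$, let $\pi_i\in\mc T_{n_i}$, and let $z_i\in\mathbb C^\times$. The representation induced from $\bigotimes\pi_iz_i^{\deg}$ has at most one $\psi$-eigenline of level $K(S)$. On it, $h$ acts by a Laurent polynomial in $z_1,\dots,z_r$ whose exponents have size $n^{O(1)}$.

Suppose that all these polynomials vanish. Then $h$ and its adjoint kill all these induced representations, hence all pseudo-Eisenstein series with cuspidal data on proper Levi subgroups. These series span a dense subspace of the orthogonal complement of the cusp forms \cite[II.1--II.2]{MW}, so $h\mc N=0$. The functionals (b) on $\mc N$ therefore span a space of dimension at most
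\[
\sum_{n=n_1+\dots+n_r,\ r\geq2}n^{O(r)}\prod_i\#\mc T_{n_i}\le N_n\sum_{j\geq1}n^{O(j)}q^{-nj/2}\ll q^{-cn}N_n.\qedhere
\]
\end{proof}

\subsection{The distribution of types}
Let $\mc M$ be the space of functions on $\Omega$ which are $\psi_y$-eigenvectors for all $y\in S\setminus\{x\}$. It is a representation of $G=\GL_n(k)$. The number of members of $\mc T_n$ of type $s$ is the multiplicity of $\sigma_s$ in the cuspidal part of $\mc M$.

Put $T=\prod_{y\in S\setminus\{x\}}(q_y-1)^n$. Let $\mu_0$ be the mass of the parabolic bundles of degree in $[0,n)$ with complete flags at $S\setminus\{x\}$ and the trivial flag at $x$. Then $N_n=T\mu_0[G:U]$.

\begin{lem}\label{lem:types}
The multiplicity of $\sigma_s$ in $\mc M$ is at most $qN_n\PP(s)+\eta_s$, where $\eta_s\geq0$ and $\sum_s\eta_s\ll q^{-cn}N_n$.
\end{lem}

\begin{proof}
The fiber of $\mc Y$ over a vector bundle $E$ is $\Aut E\backslash G_S$. The value of the character induced from $\psi_y$ at an element is bounded by $(q_y-1)^n$ times the number of complete flags fixed by that element. So the multiplicity is at most
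\[
T\sum_E\frac1{\#\Aut E}\sum_{\vartheta\in\Aut E}|\mathrm{tr}\,\sigma_s(\vartheta_x)|,
\]
where $E$ now runs over the $n^3$-bounded parabolic bundles counted by $\mu_0$. Scalars contribute at most $qN_n\PP(s)$. Let $\eta_s$ be the contribution of the other $\vartheta$.

Let $i$ be the codimension of the largest eigenspace of $\vartheta_x$ over $\bar k$. The centralizer of $\vartheta_x$ has order at most $Q^{n(n-i)}$, and there are at most $Q^n$ types. By orthogonality of characters and the Cauchy--Schwarz inequality,
\[
\sum_s|\mathrm{tr}\,\sigma_s(\vartheta_x)|\le Q^{n/2+n(n-i)/2}\ll[G:U]\,Q^{-ni/2}.
\]
The terms with $i\geq n/4$ contribute at most $n^{O(n)}Q^{-n^2/8}N_n$ to $\sum\eta_s$, by Lemma \ref{lem:simple} with $m=0$. If $i<n/4$, the eigenspace is defined over $k$. Then $\vartheta_x$ preserves a proportion $\gg Q^{-ni/2}$ of the subspaces of dimension $m=\lfloor n/2\rfloor$. These terms are therefore bounded by \eqref{eq:small}, applied to bundles with one such subspace at $x$.
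\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{The criterion}
Let $\Phi$ be an element of the Weil group at $x$ lifting the geometric Frobenius. The \emph{$v$-slopes} of a local system at $x$ are the valuations of the eigenvalues of $\Phi$. The following is a variant, at a puncture, of \cite[Prop.~3.1.2]{BWL}. It has the advantage that we need not compute the monodromy group.

\begin{prop}\label{prop:criterion}
Suppose that $\mc E\in\mc T_n$ is generated in degree $\le w$ and that its type has $r$ members. Then for every valuation $v$, the $v$-slopes of $\mc E$ at $x$ lie in $[-rw,rw]$.
\end{prop}

\begin{proof}
Let $\mc E'$ be the direct sum of the sheaves $\mathrm R^if_*\Qlbar$ which generate $\mc E$. The eigenvalues of $\Phi$ on $\mathrm H^i$ of a smooth projective variety over $F_x$ are algebraic integers \cite{Oc}. By Poincar\'e duality and hard Lefschetz, they are permuted by $z\mapsto Q^i/z$. So the slopes of $\mc E'$ lie in $[0,w]$. Let $\mathbf G$ be the monodromy group of $\mc E$. Its Lie algebra $\mathfrak g$ is a subquotient of $\End\mc E'$, so its slopes lie in $[-w,w]$.

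Suppose that two consecutive slopes of $\mc E$ differ by more than $w$. Split the stalk as $V^-\oplus V^+$ at this gap. Both summands are stable under $\mathfrak g$, hence under $\mathbf G^\circ$. As $\mc E$ is irreducible with determinant of finite order, $\mathbf G^\circ$ is semisimple \cite[1.3.9--1.3.12]{De}. It contains a power of $\Phi$, so the slopes on each of $V^\pm$ have sum zero. This is absurd.

Finally, the semisimplified Weil representation at $x$ has $r$ irreducible constituents, each with a single slope. So there are at most $r$ distinct slopes. Their gaps are at most $w$, and their sum with multiplicities is zero.
\end{proof}

\subsection{The determinant of the intertwining operator}\label{ss:det}
Fix a valuation $v$. For an isomorphism $\varphi$ between vector spaces equipped with $\mc O$-lattices, let $\delta(\varphi)$ be $v(\det\varphi)$ divided by the dimension. It is additive under composition and unchanged by induction.

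\begin{lem}\label{lem:det}
Let $\tau,\tau'$ be distinct cuspidal representations of degrees $a,b\in[L,n]$, with stable lattices $\Lambda,\Lambda'$. Then $J\colon\Lambda\times\Lambda'\to\Lambda'\times\Lambda$ satisfies $\delta(J)=v(\Gamma(\tau,\tau'))+O(1)$.
\end{lem}

\begin{proof}
Put $m=a+b$; all groups in this proof are over $k$. Let $\mc K_m$ be the lattice of $\mc O$-valued functions in the irreducible representation $\Ind_U^{\Mir_m}\psi$. Its $\psi$-eigenline is spanned by the function $\mathbf 1_m$ which is supported on $U$ and equals $\psi$ there.

The representation $\tau\times\tau'$ contains $\mc K_m\otimes\mathbb C$ exactly once. We call this the \emph{generic part}, and give it the intersection lattice. It accounts for a fraction
\[
\frac{(Q^a-1)(Q^b-1)}{Q^m-1}\geq1-2Q^{-L}
\]
of the dimension. Let $\varphi$ be a $\Mir_m$-equivariant isomorphism, defined on a subrepresentation containing the generic part, such that $Q^{O(m^2)}\varphi^{\pm1}$ are integral. Let $\varphi^\circ$ be its restriction to the generic parts. Determinants are multiplicative in exact sequences of lattices, so
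\begin{equation}\label{eq:generic}
\delta(\varphi^\circ)=\delta(\varphi)+O(m^2Q^{-L})=\delta(\varphi)+O(1).
\end{equation}

Since $\tau$ is cuspidal, there is a $\Mir_a$-isomorphism $\kappa_\tau\colon\tau\to\mc K_a\otimes\mathbb C$ with $\kappa_\tau(\xi)=\mathbf 1_a$. Rescale $\xi$ so that $\delta(\kappa_\tau)=0$. By Schur orthogonality, the image of $\mc O[\Mir_a]$ contains $\#\Mir_a\cdot\End\Lambda$. Hence the valuations of the elementary divisors of $\kappa_\tau$ differ by at most $a^2$, and $Q^{a^2}\kappa_\tau^{\pm1}$ are integral. Do the same for $\tau'$.

Let $\kappa$ be the isomorphism from the generic part of $\tau\times\tau'$ to $\mc K_m\otimes\mathbb C$ with $\kappa(f_{\tau,\tau'})=\mathbf 1_m$. Define $\kappa'$ likewise for $\tau'\times\tau$. Then $J^\circ=\Gamma(\tau,\tau')\,\kappa'^{-1}\kappa$. By \eqref{eq:JJ}, \eqref{eq:generic} and symmetry, it suffices to prove
\begin{equation}\label{eq:kappa}
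\delta(\kappa)=-ab/2+O(1).
\end{equation}

Write matrices in blocks of sizes $(b,a)$. For $0\le j\le a$, let $H_j\subset\Mir_m$ be the group of matrices $\sm gYZu$ in which $g\in\GL_b$, $u$ is upper unipotent, the columns of $Y$ of index $\le j$ vanish, and the rows of $Z$ of index $\geq j$ vanish. It acts on $\Lambda'$ by $\tau'(g)\psi(u)$. Let $V_j$ be the lattice induced from this to $\Mir_m$. Let $A_j\simeq k^b$ be the group of matrices $\sm1Y01$ with $Y$ concentrated in column $j$. We compose four kinds of maps.

\begin{enumerate}
\item Via $f\mapsto f(\sw\,\cdot)$, regard $\Lambda\times\Lambda'$ as induced from the lower block triangular group $P^-$. The functions supported on $P^-\Mir_m$ form a saturated sublattice $V$, induced from $P^-\cap\Mir_m$ to $\Mir_m$. Its span contains $f_{\tau,\tau'}$, hence the generic part. Applying $\kappa_\tau$ gives an isomorphism $V\otimes\mathbb C\to V_a\otimes\mathbb C$ with $\delta=0$.

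\item For $j=a,\dots,2$, the map $f\mapsto\sum_{y\in A_j}f(y\,\cdot)$ sends $V_j$ to $V_{j-1}$. It is induced from the group $H_jA_j$. There a function in the source is determined by its values on $A_j$. A function in the target is determined by its values on the matrices $z=\sm10Z1$ with $Z$ concentrated in row $j-1$. We have $f(yz)=\psi(-z\cdot y)f(y)$, so in these coordinates the map is the Fourier transform on $k^b$. Its square is $Q^b$ times a permutation, so $\delta=b/2$.

\item Finally, take the Fourier transform along $A_1$. The zero frequency gives $V_0$. The nonzero frequencies form one $\GL_b$-orbit, represented by $\psi|_{A_1}$, with stabilizer $\Mir_b$. We get a map $V_1\to V_0\oplus V'$ with $\delta=b/2$. Here $V'$ is induced from the subgroup of $H_0$ on which $g\in\Mir_b$, acting on $\Lambda'$ by $\tau'(g)\psi(Y_{b1})\psi(u)$.

\item Applying $\kappa_{\tau'}$ gives an isomorphism $V'\otimes\mathbb C\to\mc K_m\otimes\mathbb C$ with $\delta=0$.
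\end{enumerate}

The composite $\varphi\colon V\otimes\mathbb C\to(V_0\oplus\mc K_m)\otimes\mathbb C$ has $\delta(\varphi)=ab/2$, and \eqref{eq:generic} applies to it. It sends the $\psi$-eigenvector $f_{\tau,\tau'}$ to a multiple of $\mathbf 1_m$. Each of the $a$ Fourier transforms is a sum against $\psi^{-1}$ over a subgroup $A_j\subset U$, so it multiplies the value at $1$ of a $\psi$-eigenvector by $Q^b$. Hence $\varphi^\circ=Q^{ab}\kappa$, and \eqref{eq:kappa} follows.
\end{proof}

\subsection{The choice of valuation}
For a cuspidal representation $\tau$ of degree $d$ with character $\theta$, put $e(\tau)=(Q^d-1)/\mathrm{ord}(\theta)$.

\begin{lem}\label{lem:valuation}
Let $\tau_1,\dots,\tau_t$ be distinct cuspidal representations of degrees $d_i\le n$, and put
\[
\lambda_i=\log n+\log e(\tau_i)+\sum_{j\neq i}\gcd(d_i,d_j).
\]
There is a valuation $v$ such that $v(\Gamma(\tau_1,\tau_i))\ll d_i\lambda_1+d_1\lambda_i$ for all $i\geq2$.
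\end{lem}

\begin{proof}
Start with any valuation, and write the exponents in lowest terms as $\alpha_i=c_i/o_i$. Put $\epsilon_1=1$ and $\epsilon_i=-1$ for $i\geq2$. Let $M_i$ be the least common multiple of the numbers $\gcd(o_i,o_j)$ for $j\neq i$. Since $\gcd(o_i,o_j)$ divides $Q^{\gcd(d_i,d_j)}-1$, we have $\log M_i\ll\lambda_i$.

By Iwaniec's theorem \cite{Iw}, the gaps between consecutive integers prime to a given integer $o$ are $O(\log^22o)$. So there is a positive integer $m_i\ll M_in^2$, prime to $o_i$, with $m_i\equiv\epsilon_ic_i\bmod M_i$. The congruences $u\equiv\epsilon_im_ic_i^{-1}\bmod o_i$ reduce to $u\equiv1\bmod M_i$. They are therefore compatible, and have a solution $u$ prime to all $o_i$.

Composing the valuation with a suitable automorphism of $\mathbb C$ multiplies all exponents by $u$. For the new valuation, $\epsilon_i\alpha_i=e(\tau_i)m_i/(Q^{d_i}-1)$. The numerator is a sum of $O(\lambda_i)$ powers of $p$, and $\langle p^j/(Q^d-1)\rangle\le1/d$. Hence $\langle\epsilon_i\alpha_i\rangle\ll\lambda_i/d_i$. Now apply \eqref{eq:stick}.
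\end{proof}

\subsection{Local systems of a good type}
Call a type $s$ of degree $n$ \emph{good} if
\begin{enumerate}
\item[(i)] it has at most $L$ members;
\item[(ii)] its members of degree at least $L$ are distinct;
\item[(iii)] any one or two of its members have total degree at most $n-2L$.
\end{enumerate}
Write a good type as $s=\tau_1+\dots+\tau_t+s_0$, where the $\tau_i$ are the members of degree $d_i\geq L$ and $a=d_1$ is maximal. Then $a\geq n/L$ and $\deg s_0\le L^2$. Put $b=b(s)=n-a$ and $\lambda(s)=L^2+\sum_{i=1}^t\lambda_i$, with $\lambda_i$ as in Lemma \ref{lem:valuation}.

\begin{prop}\label{prop:good}
For a good type $s$, the number of $\mc E\in\mc T_n$ of type $s$ which are generated in degree $\le w$ is
\[
\ll N_n\PP(s)\,\frac{wL\lambda(s)}{b(s)}+\eta'_s,
\]
where $\eta'_s\geq0$ and $\sum_s\eta'_s\ll N_n/n$.
\end{prop}

\begin{proof}
If $b<4Lw$ this follows from Lemma \ref{lem:types}, so assume that $b\geq4Lw$. Choose $v$ as in Lemma \ref{lem:valuation}. Choose stable lattices $\Lambda_i\subset\tau_i$ and $\Lambda_0\subset\sigma_{s_0}$, and put $\Lambda'=\Lambda_2\times\dots\times\Lambda_t\times\Lambda_0$. The product of $\Lambda_0,\dots,\Lambda_t$, in any order, is a lattice in $\sigma_s$. Let $M\subset\mc M$ be the lattice of $\mc O$-valued functions, and let $M_c\subset M$ be the saturated sublattice of cusp forms.

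\emph{Step 1: the Hecke operator.} Let $\varpi$ be a uniformizer at $x$. The operator
\[
\mc U=\sum_{Y\in\mathrm{Mat}_{a\times b}(k)}\sm{\varpi1_a}Y0{1_b}
\]
acts by right translation on $H=\Hom_{P_{a,b}}(\Lambda_1\otimes\Lambda',M_c)=\Hom_G(\Lambda_1\times\Lambda',M_c)$. Here we use that all cusp forms are supported on $\Omega$. In particular, the eigenvalues of $\mc U$ lie in $\mc O$.

Each $\pi\in\mc T_n$ of type $s$ contributes one line to $H\otimes\mathbb C$. Let $\rho_1$ be the member of the supercuspidal support of $\pi_x$ which contains $\tau_1$, and let $\omega_1$ be its central character. We claim that $\mc U$ acts on this line by $Q^{ab/2}\omega_1(\varpi)$.

The projection of $\pi_x$ to its normalized Jacquet module along $P_{a,b}$ carries $\mc U$ to $Q^{ab/2}$ times the action of $\mathrm{diag}(\varpi1_a,1_b)$. Vectors of our level in the kernel of this projection are killed by a power of $\mc U$ \cite[\S4.1]{Ca}. Step 2 will show that $\mc U$ is invertible on $H\otimes\mathbb C$, so our line survives. An irreducible subquotient of the Jacquet module whose first factor contains $\tau_1$ must have first factor $\rho_1$, since $\tau_1$ is cuspidal and occurs only once in $s$. This proves the claim.

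By local-global compatibility, $v(\omega_1(\varpi))$ is, up to sign, $a$ times a slope of $\mc E$ at $x$. If $\mc E$ is generated in degree $\le w$, Proposition \ref{prop:criterion} shows that the eigenvalue has valuation at least $ab/2-aLw\geq ab/4$. So the number to be estimated is at most
\begin{equation}\label{eq:markov}
4\,v(\det\mc U)/ab .
\end{equation}

\emph{Step 2: factorization.} Put $\Pi=\sm0{1_b}{\varpi1_a}0$. Then $\mc U=\sum_{u\in N_{a,b}}u\sw\Pi$. The element $\Pi$ conjugates the parahoric subgroup of type $(a,b)$ onto that of type $(b,a)$, exchanging the diagonal blocks. It thus gives an isomorphism of lattices $H\simeq\Hom_G(\Lambda'\times\Lambda_1,M_c)$. Under Frobenius reciprocity, $\sum u\sw$ is the map $J^*$ induced by $J\colon\Lambda_1\times\Lambda'\to\Lambda'\times\Lambda_1$. Hence $\mc U$ is invertible over $\mathbb C$. As $M_c$ is saturated in $M$ and $J$ is integral,
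\[
v(\det\mc U)\le v\big(\det(J^*\colon\Hom_G(\Lambda'\times\Lambda_1,M)\to\Hom_G(\Lambda_1\times\Lambda',M))\big).
\]
Factor $J=J_0J_t\cdots J_2$, where $J_i$ moves $\Lambda_1$ past $\Lambda_i$. By \eqref{eq:JJ} and Lemma \ref{lem:types},
\begin{equation}\label{eq:J0}
v(\det J_0^*)\le aL^2(qN_n\PP(s)+\eta_s).
\end{equation}

\emph{Step 3: the factors $J_i$ with $i\geq2$.} The operator $J_i$ is induced from a map $j_i$ of lattices in an irreducible generic representation $\rho$ of the Levi quotient of a standard parabolic subgroup $P\subset G$. The group $P$ has three blocks, of which the middle one has size $a+d_i$ and the outer ones may be empty. By (iii), one of the outer blocks has size at least $L$.

As a $P$-module, $M$ is a direct sum over the $n^3$-bounded parabolic bundles $E$ of degree in $[0,n)$ with complete flags at $S\setminus\{x\}$ and a flag of shape $P$ at $x$. The estimate \eqref{eq:small} applies to these bundles. By Frobenius reciprocity, $J_i^*$ decomposes accordingly.

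Suppose that $E$ is simple. The fiber of $\mc Y$ over $E$ is then a torsor under $(P\times\prod_{y\neq x}B_y)/\Fq^\times$, where $B_y\subset\GL_n(k_y)$ is the Borel subgroup. As $q-1\in\mc O^\times$, the summand of $E$ is a direct summand of $\mc O[P]^{\oplus T}$. So $E$ contributes at most $T\,v(\det j_i)=T\dim\rho\cdot\delta(j_i)$ to $v(\det J_i^*)$. There are at most $q\mu_0[G:P]$ simple $E$, and $[G:P]\dim\rho=\dim\sigma_s$. By Lemmas \ref{lem:det} and \ref{lem:valuation}, together they contribute at most
\begin{equation}\label{eq:Ji}
qN_n\PP(s)\,\delta(j_i)\ll N_n\PP(s)(d_i\lambda_1+a\lambda_i).
\end{equation}

By \eqref{eq:JJ}, the other $E$ contribute at most $n^2\nu_{s,i}$, where $\nu_{s,i}$ is the multiplicity of $\rho$ in their part of $\mc M$. For fixed $P$, distinct pairs $(s,i)$ give distinct $\rho$. Each such $\rho$ contains the character of $U$ which is trivial on the unipotent radical of $P$ and equals $\psi$ on the Levi part. So the sum of these $\nu_{s,i}$ is at most the number of bundles with $U$-structure lying over a nonsimple $E$.

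Among these, the ones whose underlying completely flagged bundle is not simple number $O(q^{-cn}N_n)$. The remaining ones have no nontrivial automorphisms, so their number equals their mass, which is $O(q^{-L/5}N_n)$ by \eqref{eq:small}. There are at most $n^2$ choices of $P$. Hence
\[
\sum_{s,i}n^2\nu_{s,i}\ll n^4q^{-L/5}N_n\ll N_n/n.
\]

Adding \eqref{eq:J0} and \eqref{eq:Ji}, we find
\[
v(\det\mc U)\ll N_n\PP(s)\big(b\lambda_1+a\lambda(s)\big)+\eta'_s,\qquad \eta'_s=nL^2\eta_s+n^2\sum_i\nu_{s,i}.
\]
Since $b\le n\le aL$, the proposition follows from \eqref{eq:markov}.
\end{proof}

\subsection{General case}
It remains to sum over all types.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:count}, Lemma \ref{lem:types} and Proposition \ref{prop:good}, it suffices to show that
\[
\sum_{s\text{ not good}}\PP(s)\ll n^{-1+\varepsilon}\qquad\text{and}\qquad\sum_{s\text{ good}}\PP(s)\frac{\lambda(s)}{b(s)}\ll n^{-1+\varepsilon}
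\]
for every $\varepsilon>0$. A cuspidal representation of degree $d$ has $\PP(\tau)=1/(Q^d-1)$, and there are at most $(Q^d-1)/d$ of them. So $\sum_{\deg\tau=d}\PP(\tau)\le1/d$. Moreover $\PP(m\tau)\le4Q^{-dm}$.

Consider the first sum, and let $r(s)$ be the number of members of $s$. We have
\[
\sum_s\PP(s)(3/2)^{r(s)}\le\prod_{\deg\tau\le n}\big(1+O(Q^{-\deg\tau})\big)\le n^{O(1)}.
\]
So (i) fails with probability at most $n^{O(1)}(2/3)^L$. By \eqref{eq:sub}, condition (ii) fails with probability $O(Q^{-L})$, and (iii) fails with probability at most
\[
\sum_{n-2L<d\le n}\frac1d+\sum_{n-2L<d+d'\le n}\frac1{dd'}\ll\frac{L\log n}n .
\]

For the second sum we need two estimates. In a cyclic group of order $N$, a random element generates a subgroup of index divisible by a given divisor $e$ of $N$ with probability $1/e$. So the mean logarithm of this index is $\sum l^{-j}\log l\ll\log\log3N$, the sum being over the prime powers $l^j$ dividing $N$. Together with the divisor bound, this gives, for $d\le n$,
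\[
\sum_{\deg\tau=d}\PP(\tau)\log e(\tau)\ll\frac{\log n}d,\qquad\sum_{d'\le n}\frac{\gcd(d,d')}{d'}\le(1+\log n)\sum_{e\mid d}1\ll n^{\varepsilon/2}.
\]
Now $\lambda(s)=O(L^2)+\sum_i\log e(\tau_i)+\sum_{i\neq j}\gcd(d_i,d_j)$, and $b(s)=n-a$ depends only on $\tau_1$. So each term of $\lambda(s)/b(s)$ depends only on $\tau_1$ and at most two further members of $s$. Summing over these members by means of \eqref{eq:sub}, we obtain
\[
\sum_{s\text{ good}}\PP(s)\frac{\lambda(s)}{b(s)}\ll n^{\varepsilon/2}(\log n)^{O(1)}\sum_{a=1}^{n-1}\frac1{a(n-a)}\ll n^{-1+\varepsilon}.\qedhere
\]
\end{proof}

\end{document}
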